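\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Static black holes with only one Killing field]{Static vacuum Kaluza--Klein black holes\\ with only one Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a static vacuum black hole with Kaluza--Klein asymptotics must have a continuous symmetry besides time translation, as rotating black holes and asymptotically flat static ones do. We show that it need not. For all $d\ge3$ and $k\ge2$ we construct a static vacuum black hole asymptotic to $\R^{1,d}\times T^k$ whose only Killing fields, even locally, are the multiples of $\pd_t$. For $k\ge3$ the horizon is a single sphere. We also give a five-dimensional example with Atiyah--Hitchin asymptotics. The proof iterates a surgery on Ricci-flat manifolds which preserves nondegeneracy and destroys every Killing field that does not vanish at the surgery points.
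\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,\gamma)$ be a connected, metrically complete Riemannian manifold of dimension $D-1$ with compact nonempty boundary. Let $N$ be a smooth function, positive in the interior $\Sigma^\circ$, with $N=0$ and $dN\neq0$ on $\pd\Sigma$. The metric $-N^2dt^2+\gamma$ on $\R\times\Sigma^\circ$ solves the vacuum Einstein equation if and only if
\begin{equation}\label{eq:static}
N\,\Ric_\gamma=\nabla^2N,\qquad \Delta_\gamma N=0 .
\end{equation}
We then call it a \emph{static vacuum black hole} with horizon $\pd\Sigma$. It is \emph{asymptotic to $\R^{1,d}\times T^k$} if the complement of a compact subset of $\Sigma$ is diffeomorphic to $(\R^d-B)\times T^k$, with $B$ a ball, in such a way that
\[
|\nabla^m(\gamma-\gamma_0)|+|\nabla^m(N-1)|=O(r^{2-d-m})\qquad\text{for all } m\ge0 .
\]
Here $r$ is the radius in $\R^d$, and $\gamma_0$ is the product of the Euclidean metric with a flat metric on the torus.

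The classification of stationary black holes starts from the fact that one Killing field forces a second. If the horizon rotates, this is Hawking's rigidity theorem \cite{Haw72}, extended to analytic nondegenerate black holes in higher dimensions by Hollands--Ishibashi--Wald \cite{HIW07} and Moncrief--Isenberg \cite{MI08}. If it does not rotate, the spacetime is static \cite{SW92}. An asymptotically flat static vacuum black hole is then spherically symmetric, by the work of Israel \cite{Isr67}, Bunting--Masood-ul-Alam \cite{BM87} and Gibbons--Ida--Shiromizu \cite{GIS03}. Accordingly, the search for vacuum black holes with little symmetry, proposed by Reall \cite{Rea03}, has aimed at two Killing fields.

These theorems leave out the static case with Kaluza--Klein asymptotics, which Hollands and Ishibashi list among the open issues of the subject \cite[\S5]{HI12}. Many such solutions are known. Black strings, and the black holes localized on a circle \cite{Har04,GK04}, are invariant under $\mathrm{SO}(d)$. Black holes on Kaluza--Klein bubbles \cite{ER02,EH03,EHO05} and on other gravitational instantons \cite{CT11} have $D-2$ commuting Killing fields. As far as we know, no vacuum black hole with flat or Kaluza--Klein asymptotics and a single Killing field has been found. The goal of this article is to show that they exist.

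\begin{thm}\label{thm:main}
Let $d\ge3$ and $k\ge2$. There is a static vacuum black hole asymptotic to $\R^{1,d}\times T^k$ such that
\begin{itemize}
\item every Killing field on a connected open subset of $\R\times\Sigma^\circ$ is a constant multiple of $\pd_t$;
\item the horizon is diffeomorphic to $\Sp^{d+k-1}$ if $k\ge3$, and to $d+2$ copies of $\Sp^{d+1}$ if $k=2$.
\end{itemize}
\end{thm}

This covers every spacetime dimension $D\ge6$. In dimension five we obtain the same conclusion with an end that is a nontrivial circle fibration.

\begin{thm}\label{thm:five}
There is a five-dimensional static vacuum black hole whose local Killing fields are the constant multiples of $\pd_t$. Its horizon consists of three copies of $\Sp^3$. At infinity, $N-1$ and the difference between $\gamma$ and the Atiyah--Hitchin metric are $O(r^{-1})$.
\end{thm}

We work in Riemannian signature. Let $M^n$ be Ricci-flat and let $S\subset M$ be finite. In a flat circle bundle over $M$ with short fibers, we replace a neighborhood of each fiber over $S$ by a small Riemannian Schwarzschild--Tangherlini manifold $\R^2\times\Sp^{n-1}$, and perturb to a Ricci-flat metric. This creates one Killing field, the rotation of the circle, and destroys all those that do not vanish on $S$. The result is again nondegenerate, so the surgery can be repeated. The last circle becomes time and its fixed spheres become the horizon. The fixed sets of the earlier circles are Kaluza--Klein bubbles.

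The analytic scheme is the usual one for gluing Einstein metrics, as in Anderson's Dehn filling \cite{And06}. Applied once to $\R^d\times\Sp^1$, the surgery yields the small localized black holes whose expansions were computed in \cite{Har04,GK04}. Its obstructions are the translations of the Schwarzschild pieces, and we remove them with a finite group. For a connected horizon this leads to a difficulty. The group must rotate the first circle, in order to hold the second bubbles in place. It must also fix the position of the black hole, where that circle has positive length. We meet both requirements by giving the first circle bundle holonomy $-1$.

We do not settle the case of the product end $\R^{1,d}\times\Sp^1$, nor that of a connected horizon when $k=2$. The flat torus in Theorem \ref{thm:main} is produced by the construction and cannot be prescribed. Our examples contain bubbles, and we do not know whether spherical symmetry can fail without them.

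Lastly we mention some related work. With a negative cosmological constant, static black holes without spatial symmetry are obtained by deforming the conformal infinity \cite{ACD05}. In Theorem \ref{thm:main} the geometry at infinity is homogeneous. Small black holes have been glued into initial data by Hintz \cite{Hin24}, and into axisymmetric static solutions with positive cosmological constant by LeFloch--Rozoy \cite{LR26}. The rotating Kaluza--Klein solutions recently found in \cite{TFSS26} have no axial symmetry, but they are invariant along the extra circle.

In \S\ref{sec:prelim} we collect decay estimates and facts on Killing fields. In \S\ref{sec:approx} we study the zero modes of the local model and define the approximate solution. In \S\ref{sec:proof} we solve the equation, count Killing fields and prove both theorems.

\section{Preliminaries}\label{sec:prelim}

We write $\Delta=\operatorname{div}\nabla$ and $\delta=-\operatorname{div}$, and $\Lie$ is the Lie derivative. The Lichnerowicz operator on symmetric $2$-tensors is
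\[
Lh=\nabla^*\nabla h-2\mathring Rh+\Ric\circ h+h\circ\Ric ,
\]
with the convention $\mathring Rg=\Ric$. Kato's inequality gives, with a dimensional constant $c$,
\begin{equation}\label{eq:kato}
P|h|\le|Lh|\quad\text{where } h\ne0,\qquad P:=-\Delta-c|\Rm| .
\end{equation}

\subsection{Weighted norms}
Let $\rho>0$ be a function on a complete manifold with
\begin{equation}\label{eq:scale}
|\nabla\rho|\le C,\qquad |\nabla^m\Rm|\le C_m\rho^{-m-2}\quad(m\ge0).
\end{equation}
Fix $\alpha\in(0,1)$ and a small $c_0>0$. Let $[T]_\alpha(x)$ be the $\alpha$-H\"older quotient of a tensor $T$ at $x$, computed by parallel transport along geodesics from $x$ of length at most $c_0\rho(x)$. Set
\[
\|h\|_{m,\lambda}=\sum_{i\le m}\sup\rho^{\lambda+i}|\nabla^ih|+\sup\rho^{\lambda+m+\alpha}[\nabla^mh]_\alpha .
\]
The pullback of $\rho(x)^{-2}g$ by $\exp_x$ is uniformly controlled on a ball of fixed size. So the scale-invariant Schauder estimates hold with constants depending only on \eqref{eq:scale}, however small the injectivity radius is. In particular
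\begin{equation}\label{eq:schauder}
\|h\|_{2,\lambda}\le C\big(\|Lh\|_{0,\lambda+2}+\sup\rho^\lambda|h|\big).
\end{equation}

\subsection{Admissible manifolds}
\begin{defn}
A complete connected Ricci-flat manifold $(M,g)$ of dimension at least $4$ is \emph{admissible} if it carries a smooth proper unbounded function $r\ge1$ such that, for some integer $d\ge3$ and all $m\ge 0$,
\begin{gather*}
|\nabla r|^2=1+O(r^{2-d}),\qquad \Delta r=(d-1)r^{-1}+O(r^{1-d}),\\
|\nabla^2r|=O(r^{-1}),\qquad |\nabla^m\Rm|=O(r^{-d-m}).
\end{gather*}
If a finite group $\Gamma$ acts by isometries, $M$ is \emph{$\Gamma$-nondegenerate} when every $\Gamma$-invariant solution of $Lh=0$ that tends to $0$ at infinity vanishes.
\end{defn}

We will use the following comparison principle. Let $u\ge0$ be continuous on a closed region $U$, of class $C^2$ where it is positive, and tending to $0$ at infinity. Suppose that some $w_0$ with $\inf w_0>0$ satisfies $Pw_0>0$ on $U$. If $w>0$, $u\le w$ on $\pd U$, and $Pu\le Pw$ where $u>0$, then $u\le w$ on $U$. Indeed $(u-w)/w_0$ cannot have a positive maximum.

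On an admissible manifold
\begin{equation}\label{eq:barrier}
Pr^{-\lambda}=\lambda(d-2-\lambda)r^{-\lambda-2}+O(r^{-\lambda-d}).
\end{equation}
So the principle applies on $\{r\ge R\}$ for large $R$, with $w_0=1+r^{-1/2}$.

\begin{lem}\label{lem:decay}
Let $M$ be admissible and let $u$ be as above on $\{r\ge R\}$. Suppose that $Pu\le Cr^{-\lambda-2}$ where $u>0$, with $0<\lambda\ne d-2$. Then $u=O(r^{-\min(\lambda,d-2)})$. In particular, if $Lh=0$ and $h\to0$, then $|\nabla^mh|=O(r^{2-d-m})$ for all $m$.
\end{lem}

\begin{proof}
If $\lambda<d-2$, compare with a multiple of $r^{-\lambda}$. Otherwise use $w=r^{2-d}-r^{2-d-\eta}$ with $0<\eta<\min(1,\lambda-d+2)$. By \eqref{eq:barrier}, $Pw\ge c'r^{-d-\eta}$ for large $r$, with $c'>0$. The last statement follows from \eqref{eq:kato} and the Schauder estimates with $\rho=r$.
\end{proof}

\subsection{Local Killing fields}
Ricci-flat metrics are real analytic \cite{DK81}. We use two theorems of Nomizu \cite{Nom60} on connected analytic Riemannian manifolds. First, on a simply connected one every germ of a Killing field extends globally. Second, a pair $(v,A)\in T_xM\oplus\mathfrak{so}(T_xM)$ is the $1$-jet of a germ of a Killing field if and only if it satisfies the linear equations
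\begin{equation}\label{eq:nomizu}
(\Lie_K\nabla^m\Rm)(x)=0\quad\text{for all }m\ge0,\qquad\text{where } K(x)=v,\ \nabla K(x)=A .
\end{equation}
Let $\kk(M)$ be the space of Killing fields on the universal cover $\widetilde M$. For $S\subset M$, let $\kk(M,S)$ consist of those that vanish on the whole preimage $\widetilde S$ of $S$.

\begin{lem}\label{lem:wick}
Suppose that a connected Ricci-flat manifold $M$ has $\dim\kk(M)=1$, and that its metric is $N^2d\theta^2+\gamma$ on an open set $\Sp^1\times U$, with $N$ and $\gamma$ defined on $U$. Then the local Killing fields of $-N^2dt^2+\gamma$ on $\R\times U$ are the constant multiples of $\pd_t$.
\end{lem}

\begin{proof}
The equations \eqref{eq:nomizu} are necessary in any signature. The substitution $\theta=it$ identifies the complexified tangent spaces of the two metrics, together with the metrics and all the tensors $\nabla^m\Rm$. So the two systems \eqref{eq:nomizu} have solution spaces of equal dimension. By Nomizu's theorems this dimension is $1$.
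\end{proof}

\section{Construction of the approximate solution}\label{sec:approx}

\subsection{The local model}
Fix $n\ge4$ and put $p=n-1\ge3$ and $\beta=2/(p-1)$. Let $\sigma$ be the round metric on $\Sp^p$. The Riemannian Schwarzschild--Tangherlini metric is
\[
g_{\rm S}=N^2d\theta^2+V^{-1}dr^2+r^2\sigma,\qquad V=1-r^{1-p},\quad N=\beta\sqrt V,\quad \theta\in\R/2\pi\Z .
\]
It is smooth on $\R^2\times\Sp^p$, admissible with $d=n$, and invariant under $\mathrm O(n)\times\mathrm O(2)$. The sphere $\{r=1\}$ is called the bolt. Let $\ell$ be the distance from it. Note that $|\nabla N|=r^{-p}$.

Write $g_{\rm S}=g_B+g_F$ with $g_F=r^2\sigma$, and put $\mu=r^{-p-1}$. The sectional curvature is $p(p-1)\mu/2$ on the $\R^2$ factor, $\mu$ on planes tangent to the spheres, and $-(p-1)\mu/2$ on mixed planes. Let $e$ be the unit tensor proportional to $p\,g_B-2g_F$. The eigenvalues of $2\mathring R$ are as follows:
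\begin{itemize}
\item $(p-1)(p+2)\mu$ on $e$, and $0$ on $g_{\rm S}$;
\item $(p-1)\mu$ on mixed tensors;
\item negative on the trace-free tensors of either factor.
\end{itemize}

\subsection{Zero modes of the local model}
The next proposition is a form of the known mode analysis of this metric \cite{GPY82,IK03}. We give a direct proof.

\begin{prop}\label{prop:model}
Let $\Gamma\subset\mathrm O(n)\times\mathrm O(2)$ be a finite group that fixes no nonzero vector of $\R^n$. Then $g_{\rm S}$ is $\Gamma$-nondegenerate.
\end{prop}

\begin{lem}\label{lem:hardy}
Let $Lh=0$ and $h\to0$. If $f=\langle h,e\rangle$ has mean zero on every $\theta$-circle, then $h=0$.
\end{lem}

\begin{proof}
Let $v=|h-fe|$. The tensor $e$ is parallel along the $\R^2$ factor, so $|\nabla h|^2\ge f_\ell^2+N^{-2}f_\theta^2+v_\ell^2$. By Lemma \ref{lem:decay} we may integrate $\langle Lh,h\rangle$ by parts. With Wirtinger's inequality in $\theta$ this gives
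\begin{equation}\label{eq:energy}
0\ge\int f_\ell^2+N^{-2}f^2-(p-1)(p+2)\mu f^2+\int v_\ell^2-(p-1)\mu v^2 .
\end{equation}
For a radial function $w>0$ we have $\int u_\ell^2\ge\int(-\Delta w/w)u^2$, provided the boundary terms $\oint u^2w_\ell/w$ vanish. Take $w_1=r^{1-p}$ for $v$ and $w_2=Nr^{1-p}$ for $f$. The terms at infinity are $O(r^{1-p})$. Those at the bolt vanish, for $w_2$ because $f=O(\ell)$. From $\Delta w=r^{-p}(r^pVw_r)_r$ we find
\[
-\frac{\Delta w_1}{w_1}=(p-1)^2\mu,\qquad -\frac{\Delta w_2}{w_2}+\frac1{N^2}=2(p-1)^2\mu+\frac{1-r^{-2p}}{N^2}.
\]
For $r>1$ the last term exceeds $\frac14(p-1)^2(1+r^{1-p})$, and hence exceeds $\frac12(p-1)^2\mu$. Since $p\ge3$, we have $\frac52(p-1)\ge p+2$ and $(p-1)^2>p-1$. So \eqref{eq:energy} forces $f=v=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Let $h$ be $\Gamma$-invariant with $Lh=0$ and $h\to0$. Lemma \ref{lem:hardy} applies to $h$ minus its $\mathrm O(2)$-average, so $h$ is $\mathrm O(2)$-invariant. Both $\tr h$ and $\delta h$ are annihilated by $\nabla^*\nabla$ and tend to $0$, so they vanish. Hence $h$ solves the linearized Ricci-flat equation. We show that it is pure gauge.

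\emph{Step 1: the gauge.} Put
\[
Y=\frac{h(\pd_\theta,\pd_\theta)}{2N^2}\cdot\frac{N\nabla N}{|\nabla N|^2},\qquad h'=h-\Lie_Yg_{\rm S}.
\]
The field $Y$ is smooth, and $\nabla Y$ is bounded by Lemma \ref{lem:decay}. We have $h'(\pd_\theta,\cdot)=0$. The function $a=\frac12h'(\pd_\ell,\pd_\ell)$ is bounded. It vanishes on the bolt, because there an invariant tensor restricts to a multiple of $g_B$ on the normal plane.

Define $Z$, tangent to the spheres and zero on the bolt, by $r^2\sigma(\pd_\ell Z,\cdot)=h'(\pd_\ell,\cdot)|_{T\Sp^p}$. The right side is odd in $\ell$, so $Z$ is even in $\ell$ and therefore smooth. Then
\[
h'-\Lie_Zg_{\rm S}=2a\,d\ell^2+r^2\kappa(s),
\]
where $s=\log r$ and $\kappa(s)$ is a symmetric tensor on $\Sp^p$.

\emph{Step 2: $a=0$.} This tensor is a variation among metrics of the form $N^2d\theta^2+\varphi^2dN^2+q$, with $q$ a metric on $\Sp^p$ depending on $N$. Put $A=\pd_Nq/(2\varphi)$ and $H=\tr_qA$. As in Israel's proof \cite{Isr67}, the equation $\Delta_\gamma N=0$ and the Riccati, Codazzi and Gauss equations of the level sets give
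\begin{align}
\pd_N\log\varphi&=\varphi H, & \pd_NH&=-\Delta_q\varphi-\varphi|A|^2+H/N,\label{eq:I1}\\
\operatorname{div}_qA-dH&=N^{-1}d(\varphi^{-1}), & \mathrm{Scal}_q&=H^2-|A|^2+2H/(N\varphi).\label{eq:I2}
\end{align}
In the background $A=Hq/p$, $H=p\sqrt V/r$ and $\pd_N=(\varphi H/p)\pd_s$. The variation of $\log\varphi$ is $a$. Let $b$ be the variation of $\log H$, so that the variation of $|A|^2$ is $2bH^2/p$. Linearizing \eqref{eq:I1} gives
\[
a_s=p(a+b),\qquad b_s=-(pV)^{-1}\Delta_\sigma a-(a+b),
\]
and therefore
\[
a_{ss}-(p-1)a_s+V^{-1}\Delta_\sigma a=0\qquad\text{on }(0,\infty)\times\Sp^p .
\]
The function $e^{(p-1)s}-1$ solves the same equation. As $a$ is bounded and vanishes at $s=0$, the maximum principle gives $|a|\le\eta(e^{(p-1)s}-1)$ for every $\eta>0$. So $a=0$, and then $b=0$.

\emph{Step 3: $h$ is a Lie derivative.} Since $\varphi H=\pd_N\log\sqrt{\det q}$, we get $\tr_\sigma\kappa_s=0$. The first equation in \eqref{eq:I2} gives $\operatorname{div}_\sigma\kappa_s=0$. Applying the York decomposition to $\kappa(0)$, we can thus write
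\[
\kappa(s)=\Lie_\zeta\sigma+u\sigma+\tau(s),
\]
with $\zeta$ and $u$ independent of $s$ and with $\tau(s)$ trace-free and divergence-free. The second equation in \eqref{eq:I2} gives $\Delta_\sigma u+pu=0$. Hence $u\sigma=-\nabla^2u$, and this term can be absorbed into $\zeta$. So
\[
h=\Lie_Xg_{\rm S}+r^2\tau,\qquad X=Y+Z+\zeta .
\]

The tensor $r^2\tau$ is smooth and solves the linearized Ricci-flat equation. It is trace-free and divergence-free for $g_{\rm S}$, so $L(r^2\tau)=0$. The restriction of $\Lie_Xg_{\rm S}$ to a sphere is a Lie derivative of $\sigma$ plus a function times $\sigma$. So $\tau(s)$ is the trace-free divergence-free part of $r^{-2}h|_{T\Sp^p}$, and it tends to $0$ in $C^\infty(\Sp^p)$. Since $\langle r^2\tau,e\rangle=0$, Lemma \ref{lem:hardy} gives $\tau=0$.

\emph{Step 4: $h=0$.} By averaging we may take $X$ invariant under $\Gamma$ as well as $\mathrm O(2)$. We regard it as a vector field on $\{|x|=r\geq 2\}\subset\R^n$. The identity $\nabla^2X=\Rm*X+\nabla h$, written schematically, gives
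\[
|\pd^2X|\le Cr^{1-n}\big(1+|\pd X|+r^{-1}|X|\big).
\]
By Gronwall's inequality $\pd X$ is bounded, so $\pd^2X=O(r^{1-n})$. As $n\ge4$, it follows that $X=\Omega x+x_0+o(1)$ with $\Omega$ and $x_0$ constant. The matrix $\Omega$ is skew because $h\to0$, so $\Omega x$ is a Killing field. The vector $x_0$ is fixed by $\Gamma$, so $x_0=0$. Finally, $\tr h=0$ and $\delta h=0$ give $\nabla^*\nabla(X-\Omega x)=0$. By the maximum principle $X=\Omega x$, and so $h=0$.
\end{proof}

\subsection{Gluing}\label{sec:gluing}
Let $(M,g)$ be admissible of dimension $n$. Let $E\to M$ be a principal $\mathrm U(1)$-bundle with a flat connection. In flat trivializations, $E$ carries the Ricci-flat metrics
\[
g^E_\eps=g+\beta^2\eps^2d\theta^2 .
\]
Let $G\supset\mathrm U(1)$ be a compact Lie group of diffeomorphisms of $E$. We assume that each element covers an isometry of $M$ preserving $r$, and acts on the fibers by $\theta\mapsto\pm\theta+\mathrm{const}$ in flat trivializations. Let $S\subset M$ be finite, nonempty and $G$-invariant.

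Near each $z\in S$ take normal coordinates $x\in\R^n$ and a flat trivialization. Remove $\{|x|<\eps\}\times\Sp^1$ from $E$, and collapse the circles over $\{|x|=\eps\}$. Call the result $M_\eps$. The map $(x,\theta)\mapsto(x/\eps,\theta)$ identifies a neighborhood of the new sphere with a neighborhood of the bolt in the local model, and this defines the smooth structure. In these coordinates $G$ acts through $\mathrm O(n)\times\mathrm O(2)$, so it acts on $M_\eps$.

Fix a smooth $G$-invariant function $\rho>0$ on $M-S$, equal to $|x|$ near $S$ and to $r$ near infinity. It induces a function $\rho\ge\eps$ on $M_\eps$. Let $\chi$ be a cutoff function of $\rho/\sqrt\eps$, equal to $1$ for $\rho\le\sqrt\eps$ and to $0$ for $\rho\ge2\sqrt\eps$. The approximate solution is the $G$-invariant metric
\[
g_\eps=\chi\,\eps^2g_{\rm S}+(1-\chi)\,g^E_\eps .
\]
It satisfies \eqref{eq:scale} uniformly in $\eps$. Since $n\ge4$, on the necks $\{2\eps\le\rho\le\rho_0\}$, with $\rho_0$ small and fixed, we have
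\begin{equation}\label{eq:neck}
g_\eps=dx^2+\beta^2\eps^2d\theta^2+O(\rho^2+\eps^2\rho^{-2}),
\end{equation}
where each derivative costs a factor $\rho^{-1}$. So $\Ric(g_\eps)$ is bounded and supported in $\{\sqrt\eps\le\rho\le2\sqrt\eps\}$, and
\begin{equation}\label{eq:error}
\|\Ric(g_\eps)\|_{0,5/2}\le C\eps^{5/4}.
\end{equation}

\section{Proof of the main theorem}\label{sec:proof}

Both theorems follow from the next statement, which we prove in \S\S\ref{sec:linear}--\ref{sec:killing}.

\begin{thm}\label{thm:surgery}
In the setting of \S\ref{sec:gluing}, let $\Gamma\subset G$ be a finite subgroup such that
\begin{enumerate}
\item[(a)] $M$ is $\Gamma$-nondegenerate;
\item[(b)] for each $z\in S$, the stabilizer $\Gamma_z$ fixes no nonzero vector of $T_zM$.
\end{enumerate}
Then for all small $\eps$ there is a $G$-invariant Ricci-flat metric $\hat g_\eps$ on $M_\eps$ such that
\begin{enumerate}
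\item $|\nabla^m(\hat g_\eps-g^E_\eps)|=O(r^{2-d-m})$ for all $m$, so that $(M_\eps,\hat g_\eps)$ is admissible;
\item $(M_\eps,\hat g_\eps)$ is $\Gamma$-nondegenerate;
\item $\dim G\le\dim\kk(M_\eps)\le1+\dim\kk(M,S)$.
\end{enumerate}
\end{thm}

Here $r$ is extended from the end to a $G$-invariant function on $M_\eps$.

\subsection{A uniform lower bound for $L$}\label{sec:linear}
From now on $L$ and the norms refer to $g_\eps$ and $\rho$.

\begin{prop}\label{prop:inverse}
There is $C$ such that the following holds for all small $\eps$. For each $\Gamma$-invariant $f$ with $\|f\|_{0,5/2}<\infty$ there is a unique $\Gamma$-invariant $h$ with $Lh=f$ and $h\to0$ at infinity. It satisfies
\[
\|h\|_{2,1/2}\le C\|f\|_{0,5/2}.
\]
If $f$ is $G$-invariant, so is $h$.
\end{prop}

\begin{proof}
Let $1/\eps\le T\le\infty$. Let $h$ be a $\Gamma$-invariant solution of $Lh=f$ on $\{\rho\le T\}$ that vanishes on the boundary, or tends to $0$ if $T=\infty$. We claim that
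\begin{equation}\label{eq:sup}
\sup\rho^{1/2}|h|\le C\|f\|_{0,5/2},
\end{equation}
with $C$ independent of $T$ and of small $\eps$.

By \eqref{eq:barrier} and \eqref{eq:neck} there are $R,c_1>0$, independent of $\eps$, such that $P\rho^{-1/2}\ge c_1\rho^{-5/2}$ on $\{R\eps\le\rho\le1/R\}$ and on $\{\rho\ge R\}$. Apply the comparison principle with $w_0=\rho^{-1/2}$ on the first region and $w_0=1+\rho^{-1/2}$ on the second. We get
\[
\sup\rho^{1/2}|h|\le\max\Big(\sup_W\rho^{1/2}|h|,\ c_1^{-1}\|f\|_{0,5/2}\Big),\qquad W=\{\rho\le R\eps\}\cup\{1/R\le\rho\le R\}.
\]
So if the claim fails, there are $\eps_i\to0$ and solutions $h_i$ with $\|f_i\|_{0,5/2}\to0$ such that $\rho^{1/2}|h_i|$ has maximum $1$, attained in $W$. After passing to a subsequence there are two cases.

\emph{The maxima lie in the component of $\{\rho\le R\eps_i\}$ at a fixed $z\in S$.} On $\{\rho\le\sqrt{\eps_i}\}$ we have $\eps_i^{-2}g_{\eps_i}=g_{\rm S}$, and the tensors $\eps_i^{-3/2}h_i$ have $g_{\rm S}$-norm at most $r^{-1/2}$. By the Schauder estimates they subconverge in $C^2_{\rm loc}$ to a nonzero, decaying, $\Gamma_z$-invariant solution of $Lh=0$ on the local model. By (b), this contradicts Proposition \ref{prop:model}.

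\emph{The maxima lie in $\{1/R\le\rho\le R\}$.} In a flat trivialization, unwrap the fiber and put $y=\beta\eps_i\theta$. Over compact subsets of $M-S$ the metric is then $g+dy^2$, and the $h_i$ subconverge in $C^2_{\rm loc}$. Their periods in $y$ tend to $0$, so the limits do not depend on $y$. They therefore patch to a nonzero tensor $h_M+2\omega\,dy+u\,dy^2$ over $M-S$, of norm at most $\rho^{-1/2}$, with
\[
L_gh_M=0,\qquad\nabla^*\nabla\omega=0,\qquad\Delta u=0 .
\]
The singularities at $S$ are removable, since $1/2<n-2$. By the maximum principle $\omega=0$ and $u=0$, and by (a) $h_M=0$. This contradiction proves \eqref{eq:sup}.

For finite $T$, \eqref{eq:sup} and the Fredholm alternative solve the $\Gamma$-invariant Dirichlet problem. Letting $T\to\infty$ gives a solution on $M_\eps$. Uniqueness follows from \eqref{eq:sup}, and the estimate from \eqref{eq:schauder}. If $f$ is $G$-invariant, the $G$-average of $h$ is also a solution, so it equals $h$.
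\end{proof}

\subsection{The remainder term and the exact solution}
Put $\xi=(\delta h+\frac12d\tr h)^\sharp$, computed with $g_\eps$, and consider the gauged equation
\begin{equation}\label{eq:gauged}
\Ric(g_\eps+h)+\tfrac12\Lie_\xi(g_\eps+h)=0 .
\end{equation}
Its left side is $\Ric(g_\eps)+\frac12Lh+Q(h)$. The remainder $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients smooth in $h$. Since $\rho\ge\eps$, we have $\|h\|_{2,0}\le\eps^{-1/2}\|h\|_{2,1/2}$. When the right side is small for $h$ and $h'$,
\[
\|Q(h)-Q(h')\|_{0,5/2}\le C\eps^{-1/2}\big(\|h\|_{2,1/2}+\|h'\|_{2,1/2}\big)\|h-h'\|_{2,1/2}.
\]
By \eqref{eq:error} and Proposition \ref{prop:inverse}, the map $h\mapsto-2L^{-1}(\Ric(g_\eps)+Q(h))$ is a contraction of a ball of radius $C\eps^{5/4}$ in the space of $G$-invariant tensors. Its fixed point solves \eqref{eq:gauged}, is smooth by elliptic regularity, and satisfies
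\begin{equation}\label{eq:small}
\|h\|_{2,1/2}\le C\eps^{5/4},\qquad\|h\|_{2,0}\le C\eps^{3/4}.
\end{equation}
Put $\hat g_\eps=g_\eps+h$.

To see that $\xi=0$ we follow Figueras--Lucietti--Wiseman \cite{FLW11}. The contracted Bianchi identity applied to \eqref{eq:gauged} gives $\nabla^*\nabla\xi=\Ric(\xi)$ for the metric $\hat g_\eps$. Using \eqref{eq:gauged} again,
\[
\Delta|\xi|^2=2|\nabla\xi|^2+\xi(|\xi|^2).
\]
As $\xi\to0$ at infinity, the maximum principle gives $\xi=0$. So $\hat g_\eps$ is Ricci-flat.

On the end, $g_\eps=g^E_\eps$ and $Lh=-2Q(h)$. If $\|h\|_{2,\lambda}<\infty$ and $2\lambda\ne d-2$, then Lemma \ref{lem:decay} and \eqref{eq:schauder} allow us to replace $\lambda$ by $\min(2\lambda,d-2)$. Starting from $\lambda=1/3$, we reach $\lambda=d-2$ in finitely many steps. The higher Schauder estimates then give (1).

For (2), let $h_1$ be a decaying $\Gamma$-invariant solution of $L_{\hat g_\eps}h_1=0$. By Lemma \ref{lem:decay}, $\|h_1\|_{2,1/2}<\infty$. Proposition \ref{prop:inverse} and \eqref{eq:small} give
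\[
\|h_1\|_{2,1/2}\le C\|(L-L_{\hat g_\eps})h_1\|_{0,5/2}\le C\eps^{3/4}\|h_1\|_{2,1/2}.
\]
So $h_1=0$ for small $\eps$.

\subsection{Killing fields of the glued metric}\label{sec:killing}
It remains to prove (3). The lower bound holds because $G$ acts effectively.

The bundle $E$ pulls back to $\widetilde M\times\Sp^1$. Performing the surgery at all points of $\widetilde S$ gives a covering of $M_\eps$. It is simply connected by van Kampen's theorem, so it is $\widetilde M_\eps$.

We first find functions that every Killing field preserves. Let $2c_2>0$ be the value of $|\Rm|$ on the bolt of $g_{\rm S}$, and let
\[
F=\{\eps^2|\Rm(\hat g_\eps)|\ge c_2\}\subset\widetilde M_\eps .
\]
By \eqref{eq:scale} and \eqref{eq:small}, $F$ contains all the new bolts and lies in $\{\rho\le C\eps\}$. For $z\in\widetilde S$, let $F_z$ be the part of $F$ in the component of $\{\rho\le C\eps\}$ at $z$. A Killing field on $\widetilde M_\eps$ is complete. Its flow preserves $F$, hence each $F_z$, and hence the function $\operatorname{dist}(\cdot,F_z)$.

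The components of $\{\rho\le2\sqrt\eps\}$ have diameter $O(\sqrt\eps)$ and are uniformly separated. Outside them, the projection to $\widetilde M$ is a Riemannian submersion up to a factor $1+O(\eps^{3/4})$, with fibers of length $O(\eps)$. Therefore
\begin{equation}\label{eq:dist}
\operatorname{dist}(\cdot,F_z)\longrightarrow\operatorname{dist}_{\widetilde M}(\cdot,z)\qquad\text{as }\eps\to0,
\end{equation}
uniformly over compact subsets of $\widetilde M-\widetilde S$.

Now suppose that $\dim\kk(M_{\eps_i})\ge m$ along a sequence $\eps_i\to0$. Unwrap the fiber as before. The metrics converge to $g+dy^2$ in $C^2_{\rm loc}$ on $(\widetilde M-\widetilde S)\times\R$. For each $i$ choose $m$ Killing fields whose $1$-jets at a fixed point are orthonormal. Along curves, the $1$-jet of a Killing field solves a linear differential equation whose coefficients are given by the connection and the curvature. So a subsequence converges in $C^1_{\rm loc}$ to $m$ independent Killing fields of $g+dy^2$.

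The periods tend to $0$, so the limits do not depend on $y$. Each is therefore of the form $K+c\,\pd_y$, with $c$ constant and $K$ a Killing field on $\widetilde M-\widetilde S$. By Nomizu's theorem $K$ extends to $\widetilde M$. By \eqref{eq:dist} it is tangent to all small spheres about every $z\in\widetilde S$, so $K(z)=0$. Hence $m\le1+\dim\kk(M,S)$. This completes the proof of Theorem \ref{thm:surgery}.\qed

\subsection{Proof of Theorem \ref{thm:main}}
We first record how the last surgery produces a black hole.

\begin{prop}\label{prop:bh}
Let $(M^n,g)$ be admissible, and let a finite group $\Gamma$ of isometries preserve $r$ and a finite nonempty set $S$. Assume \textup{(a)}, \textup{(b)} and $\kk(M,S)=0$. Then the complement $\Sigma$ of small open balls about the points of $S$ carries a static vacuum black hole whose local Killing fields are the constant multiples of $\pd_t$. It satisfies $|\nabla^m(\gamma-g)|+|\nabla^m(N-1)|=O(r^{2-d-m})$ for all $m$.
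\end{prop}

\begin{proof}
Apply Theorem \ref{thm:surgery} with $E=M\times\Sp^1$ and $G=\Gamma\times\mathrm O(2)$. By $\mathrm O(2)$-invariance, $\hat g_\eps=\beta^2\eps^2N^2d\theta^2+\gamma$ on the complement $\Sp^1\times\Sigma^\circ$ of the new bolts. The fixed set of $\theta\mapsto-\theta$ is a complete smooth hypersurface, namely the double of $\Sigma$. So $\gamma$ and $N$ are smooth up to $\pd\Sigma$, where $N=0$ and $|\nabla N|=(\beta\eps)^{-1}$. Ricci-flatness of $\hat g_\eps$ is \eqref{eq:static}, and the asymptotics follow from (1). By (3), $\dim\kk(M_\eps)=1$, and Lemma \ref{lem:wick} applies.
\end{proof}

\emph{The first bubble.} Let $j\ge1$ and let $M_0=\R^d\times(\R^j/\Z^j)$ be flat. By the maximum principle it is nondegenerate for every group. Let $E$ be the quotient of $\R^d\times\R^j\times\R/2\pi\Z$ by
\[
(x,y,\theta)\sim(x,\,y+m,\,\theta+\pi m_1),\qquad m\in\Z^j .
\]
This flat bundle has holonomy $-1$ around the first circle of the torus. Its total space is the product of $\R^d$ with a flat torus $T^{j+1}$. The involutions
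\[
\iota(x,y,\theta)=(x,-y,\theta+\pi),\qquad \varsigma(x,y,\theta)=(x,y,-\theta)
\]
descend to $E$. Let $v_0,\dots,v_d\in\Sp^{d-1}$ be the vertices of a regular simplex, with symmetry group $\mathfrak S_{d+1}\subset\mathrm O(d)$. Take
\[
G=\mathrm O(d)\times\langle\iota\rangle\times\mathrm O(2),\qquad\Gamma=\mathfrak S_{d+1}\times\langle\iota\rangle\times\langle\varsigma\rangle,\qquad S=\{0\}.
\]
Condition (b) holds, since $\mathfrak S_{d+1}$ fixes no nonzero vector of $\R^d$ and $\iota$ fixes none of $\R^j$. The Euclidean Killing fields vanishing on $\{0\}\times\Z^j$ form $\mathfrak{so}(d)$. So Theorem \ref{thm:surgery} gives a $\Gamma$-nondegenerate admissible manifold $M_1$, asymptotic to $\R^d\times T^{j+1}$. The two bounds in (3) agree, whence
\[
\kk(M_1)=\mathfrak{so}(d)\oplus\R K_1,\qquad K_1=\pd_\theta .
\]

We single out $d+2$ points of $M_1$.
\begin{itemize}
\item The vertices $v_i$, regarded as points $(v_i,0)$ of the bolt $\Sp^{d+j-1}\subset\R^d\oplus\R^j$. Here $T_{v_i}M_1=v_i^\perp\oplus\R^j\oplus\R^2$, with $v_i^\perp\subset\R^d$. The stabilizer of $v_i$ in $\mathfrak S_{d+1}$ fixes no nonzero vector of $v_i^\perp$. The map $\iota$ fixes $v_i$ and acts as $-1$ on $\R^j\oplus\R^2$.
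\item The point $z_*=[0,\frac12e_1,0]$. Because of the holonomy, $\iota$ sends $[x,\frac12e_1+y,\theta]$ to $[x,\frac12e_1-y,\theta]$. So all of $\Gamma$ fixes $z_*$, and it fixes no nonzero tangent vector there.
\end{itemize}
Thus (b) holds at each of these points. The field $K_1$ vanishes on the bolt but not at $z_*$, and no nonzero element of $\mathfrak{so}(d)$ annihilates all the $v_i$. Hence
\begin{equation}\label{eq:count}
\kk(M_1,\{v_0,\dots,v_d\})=\R K_1,\qquad\kk(M_1,\{v_0,\dots,v_d,z_*\})=0 .
\end{equation}

\emph{The case $k=2$.} Take $j=1$, and apply Proposition \ref{prop:bh} to $M_1$, $\Gamma$ and $S=\{v_0,\dots,v_d,z_*\}$.

\emph{The case $k\ge3$.} Take $j=k-2$. Apply Theorem \ref{thm:surgery} to $M_1$ with the trivial bundle, the same $\Gamma$, the set $S=\{v_0,\dots,v_d\}$, and
\[
G=\big(\mathfrak S_{d+1}\times\langle\iota\rangle\times\mathrm O(2)\big)\times\mathrm O(2).
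\]
The last factor acts on the new circle, with coordinate $\theta'$. We obtain a $\Gamma$-nondegenerate admissible manifold $M_2$, asymptotic to $\R^d\times T^k$. By (3) and \eqref{eq:count}, $\kk(M_2)$ is spanned by $K_1$ and $K_2=\pd_{\theta'}$.

Let $\Gamma'$ be generated by $\Gamma$ and $\theta'\mapsto-\theta'$. Since $\Gamma'\supset\Gamma$, the manifold $M_2$ is $\Gamma'$-nondegenerate. The group $\Gamma'$ fixes the point $z'=(z_*,0)$ and no nonzero tangent vector there. The vectors $K_1(z')$ and $K_2(z')$ are independent, so $\kk(M_2,\{z'\})=0$. Proposition \ref{prop:bh} with $S=\{z'\}$ gives a black hole whose horizon is a single sphere $\Sp^{d+k-1}$.\qed

\subsection{Proof of Theorem \ref{thm:five}}
Let $M$ be the Atiyah--Hitchin manifold. We use the following facts from \cite{AH88}. It is a complete hyperk\"ahler $4$-manifold with $\pi_1=\Z/2$. The group $\mathrm{SO}(3)$ acts isometrically, with principal orbits $\mathrm{SO}(3)/(\Z/2)^2$ and one singular orbit $\R P^2=\mathrm{SO}(3)/\mathrm O(2)$. At infinity the metric is exponentially close to a finite quotient of the Taub--NUT metric of negative mass, so $M$ is admissible with $d=3$. On distant orbits the three coefficients of the invariant metric are distinct. We also use Hitchin's theorem \cite{Hit00} that the $L^2$ harmonic $2$-forms on $\widetilde M$ are the multiples of Sen's form \cite{Sen94}. That form is odd under the deck transformation, so $M$ has no nonzero $L^2$ harmonic $2$-form.

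\emph{Nondegeneracy.} Orient $M$ so that $\Lambda^+$ is spanned by parallel forms. The bundle of symmetric tensors is $\R g\oplus(\Lambda^+\otimes\Lambda^-)$, and $L$ becomes the scalar Laplacian together with three copies of the Hodge Laplacian on $\Lambda^-$. Let $\omega$ be a decaying anti-self-dual form in the kernel of the latter. By Lemma \ref{lem:decay}, $\omega=O(r^{-1})$ and $\nabla\omega=O(r^{-2})$. The level sets of $r$ have volume $O(r^2)$, so integration by parts shows that $\omega$ is closed.

Closed anti-self-dual forms satisfy $|\nabla\omega|^2\ge\frac32|\nabla|\omega||^2$ \cite{Sea91}. With the Weitzenb\"ock formula this gives $P|\omega|^{1/2}\le0$ where $\omega\ne0$. By Lemma \ref{lem:decay}, $\omega=O(r^{-2})$. So $\omega\in L^2$, and $\omega=0$. Thus (a) holds for every group.

\emph{Killing fields.} The function $|\Rm|^2$ is analytic, nonconstant and $\mathrm{SO}(3)$-invariant. So every Killing field on $\widetilde M$ is tangent to the orbits. It is determined by its restriction to one principal orbit. A left-invariant metric on $\mathrm{SU}(2)$ with three distinct coefficients has a three-dimensional isometry group. Hence $\kk(M)=\mathfrak{so}(3)$.

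Let $S\subset\R P^2$ consist of the three coordinate axes, and let $\Gamma$ be the rotation group of the cube. Then $\kk(M,S)=0$. The isotropy group $\mathrm O(2)$ of $z\in S$ acts transitively on the unit normal circle, with stabilizer of order four. So $\mathrm{SO}(2)$ acts with weight $2$ on the normal plane and with weight $1$ on $T_z\R P^2$. The quarter turn about the axis $z$ therefore fixes no nonzero vector of $T_zM$, which is (b). Proposition \ref{prop:bh} completes the proof.\qed

\end{document}
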